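\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\vv}{{\vee\vee}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}

\begin{document}

\title[K\"ahlerness of moduli spaces of semistable sheaves]{K\"ahlerness of moduli spaces of semistable sheaves over compact K\"ahler manifolds}
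\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact moduli space of Gieseker semistable torsion-free sheaves over a compact K\"ahler manifold, with its reduced structure, is a K\"ahler space. The dimension, the Chern character and the polarization are arbitrary, and strictly semistable sheaves are allowed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over a projective manifold the moduli spaces of semistable sheaves are projective, because Geometric Invariant Theory builds them together with an ample line bundle. Over a compact K\"ahler manifold this construction is not available, and one asks whether the moduli spaces are at least K\"ahler.

The question has mostly been studied for K3 surfaces. When the rank and the first Chern class are coprime and the K\"ahler class is generic, Perego and Toma \cite{PT} proved that the moduli space of slope-stable sheaves is a compact holomorphically symplectic manifold. Perego \cite{Pe} conjectured that it is K\"ahler, and his main theorem asserts this under the condition $b_2=h^{2,0}+h^{1,1}+h^{0,2}$. Liu and Shen \cite{LS} recently repaired a gap in that argument and removed the condition. Both proofs use the period map and the K\"ahler cone of hyperk\"ahler manifolds, so they are confined to smooth symplectic moduli spaces.

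In any dimension, the Weil--Petersson form is a K\"ahler metric on the moduli space of stable vector bundles. Its extension as a positive current is studied in \cite{Te,BiS,BuS2}. This form alone cannot answer the question, since it vanishes on many families of sheaves having the same double dual.

Here we answer the question in every dimension, for singular moduli spaces as well as for smooth ones. Compactness is the only hypothesis.

\subsection{Main definitions and notations}

Throughout, $X$ is a compact connected complex manifold of dimension $n$ with a K\"ahler form $\omega$, and $dd^c=i\partial\bar\partial$. Complex spaces are reduced and Hausdorff. A property holds at a \emph{general} point if it holds outside a nowhere dense closed analytic subset. We write $\pi:T\times X\to T$ for the projection, and $F_t$ for the fibre of a sheaf $\cF$ on $T\times X$. Real polynomials in $k$ are ordered by their values for $k\gg0$.

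\begin{defn}
The \textbf{Hilbert polynomial} of a coherent sheaf $E$ on $X$ is $P_E(k)=\int_X\ch(E)e^{k\omega}\td_X$. If $\rk E>0$, its \textbf{reduced polynomial} is $P_E/\rk E$ and its \textbf{slope} is $c_1(E)\cdot\omega^{n-1}/\rk E$. A torsion-free sheaf is \textbf{semistable} if no non-zero subsheaf has a larger reduced polynomial.
\end{defn}

Stability, polystability, S-equivalence and slope-(semi)stability have their usual meaning. We fix $v\in H^{2*}(X,\mathbb Q)$ of rank $r>0$, slope $\mu$ and reduced polynomial $p$. We let $M=M_v(X,\omega)$ be the set of S-equivalence classes of semistable sheaves with Chern character $v$. It is a complex space by Theorem \ref{thm:space} below.

Smooth functions on a complex space $Y$ are taken as in \cite{Va2}. They are locally given by smooth functions on an ambient manifold, modulo the ideal generated by the equations of $Y$ and their conjugates. Their Levi forms are then defined on the Zariski tangent spaces. Let $PH$ be the sheaf of real parts of holomorphic functions.

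\begin{defn}
Let $\varphi_i$ be smooth real functions on the members of an open cover of $Y$, with $\varphi_i-\varphi_j\in PH$. The form $dd^c\varphi_i$ \textbf{represents} the class of this cocycle in $H^1(Y,PH)$. A class is \textbf{K\"ahler} if it can be represented with strictly plurisubharmonic $\varphi_i$, and $Y$ is a \textbf{K\"ahler space} if it has such a class.
\end{defn}

On a manifold, $H^1(Y,PH)$ is the Bott--Chern group $H^{1,1}_{BC}(Y,\R)$.

\subsection{Main results and structure of the paper}

\begin{thm}\label{thm:main}
Let $X$ be a compact K\"ahler manifold, $\omega$ any K\"ahler class and $v$ any Chern character of positive rank. Every compact analytic subset of $M_v(X,\omega)$ is a K\"ahler space. In particular, $M_v(X,\omega)$ is K\"ahler whenever it is compact.
\end{thm}

The moduli spaces of \cite{PT} are compact open subsets of $M$, so the K\"ahlerness theorems of \cite{Pe} and \cite{LS} are special cases. Here are two consequences in arbitrary dimension.

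\begin{cor}\label{cor:base}
Let $T$ be a compact complex space carrying a flat family of semistable sheaves on $X$ in which each S-equivalence class occurs finitely many times. Then $T$ is K\"ahler.
\end{cor}

\begin{cor}\label{cor:flat}
For $v=(r,0,\dots,0)$, the space $M$ is a compact K\"ahler space homeomorphic to $\Hom(\pi_1(X),U(r))/U(r)$.
\end{cor}

\begin{oss}
We do not prove that $M$ is always compact. That is a boundedness problem, independent of the arguments given here. Nor do we consider non-reduced structures on $M$.
\end{oss}

The proof of Theorem \ref{thm:main} has three parts. In Section 2 we construct $M$ and the classes among which a K\"ahler class will be found. Put
$$\eta(k)=p(k)\,\frac{\omega^n}{\int_X\omega^n}-e^{k\omega}\td_X=\sum_{j=0}^{n-1}\eta_jk^j ,$$
where $\td_X$ is the Todd form of $\omega$.

\begin{thm}\label{thm:space}
\begin{enumerate}
\item The set $M$ has a structure of complex space which makes it a coarse moduli space for flat families of semistable sheaves over reduced bases.
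\item There is a flat family whose classifying map $\widehat M\to M$ is projective and surjective.
\item There are classes $\lambda_0,\dots,\lambda_{n-1}\in H^1(M,PH)$ with the following property. For every flat family $\cE$ over a compact manifold $T$, with classifying map $f:T\to M$, the class $f^*\lambda_j$ is the $(1,1)$-part of $\pi_*(\ch_{BC}(\cE)\,\eta_j)$.
\end{enumerate}
\end{thm}

Here $\ch_{BC}$ is the Bott--Chern character of Bismut, Shen and Wei \cite{BSW}. Our charts are the Ext-quiver models found by Toda \cite{Td} for projective manifolds. We compare their morphisms by the argument that Buchdahl and Schumacher \cite{BuS1} use for vector bundles.

In Section 3 we attach to a compact complex space $Y$ a cone $\cH(Y)$ of \emph{harmonic currents}. On a manifold they give the positive $dd^c$-closed currents of bidimension $(1,1)$. We prove the following form of the criterion of Harvey and Lawson \cite{HL}.

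\begin{thm}\label{thm:crit}
A class $\lambda\in H^1(Y,PH)$ is K\"ahler if $\langle S,\lambda\rangle>0$ for every non-zero $S\in\cH(Y)$.
\end{thm}

The heart of the paper is Section 4, where we prove:

\begin{thm}\label{thm:pos}
Let $Y\subseteq M$ be a compact analytic subset. For every non-zero $S\in\cH(Y)$, the polynomial $\lambda(S)=\sum_j\langle S,\lambda_j\rangle k^j$ is positive for $k\gg0$.
\end{thm}

For curves in the moduli spaces of \cite{PT}, an inequality of this kind is a step in \cite{LS}. It is also close to the positivity lemma of Bayer and Macr\`\i\ \cite{BM}. Curves do not detect K\"ahler classes in general, and $Y$ may contain none. The idea is that an extremal harmonic current behaves enough like an irreducible curve to support a theory of slopes on the base of a family.

\section{The moduli space and its tautological classes}

We use two results of Toma \cite{To}. They hold for coherent sheaves on $T\times X$, and more generally on a smooth proper K\"ahler family over $T$.
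\begin{itemize}
\item[(T1)] The relative Douady space of quotients with a given Hilbert polynomial is proper over $T$.
\item[(T2)] In a flat family, semistability and slope-stability are Zariski open conditions.
\end{itemize}

\subsection{Superconnections}

A \emph{superconnection} on a complex manifold is a graded smooth vector bundle $V$ of finite rank, with an operator $D$ of total degree one on $\mathcal A^{0,\bullet}(V)$ which satisfies the Leibniz rule for $\bar\partial$ and $D^2=0$. For two superconnections, the spaces
$$L^j(V,V')=\bigoplus_qA^{0,q}(\Hom^{j-q}(V,V'))$$
form an elliptic complex with differential $d=[D,\cdot\,]$. On a compact manifold, every bounded complex with coherent cohomology is represented by a superconnection, and $L$ computes the Ext groups \cite{Bl,BSW}.

Two representatives of the same object become isomorphic, compatibly with their identification, after adding contractible superconnections. Indeed, a homotopy equivalence $V\to V'$ gives an injection $V\to V'\oplus\mathrm{Cone}(1_V)$ with contractible cokernel, and this injection splits. A sheaf has a representative in degrees $\le0$, since a top term of positive degree can be cancelled against a subbundle of the preceding term.

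A \emph{family} over a complex space $T$ is a holomorphic map $\alpha:T\to L^1(V,V)$ with $d\alpha+\alpha^2=0$, so that each $D+\alpha(t)$ is a superconnection on $X$.

\begin{lem}\label{lem:fam}
\begin{enumerate}
\item Locally on $T\times X$, a family is isomorphic to the relative Dolbeault complex of a complex of holomorphic bundles. Hence it defines a flat family of sheaves near every $t$ at which it represents a sheaf.
\item If $T$ is a manifold, every superconnection on $T\times X$ is isomorphic, locally on $T$, to $\bar\partial_T+D+\alpha$ for some family $\alpha$.
\item Let $\cE$ be a flat family of sheaves and let $(V,D)$ represent $E_{t_0}$. Near $t_0$, the sheaf $\cE$ is defined by a family with $\alpha(t_0)=0$. Two such families are conjugate by a holomorphic map $g:T\to L^0$ with $g(t_0)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In a trivialization, write the operator as $d\bar z_1\wedge(\partial/\partial\bar z_1+\gamma)+D_1$, where $\gamma$ and $D_1$ do not involve $d\bar z_1$. On a small disc, the Cauchy transform and a Neumann series give an invertible solution of $\partial g/\partial\bar z_1=-\gamma g$. It is holomorphic in every variable in which $\gamma$ is. After conjugating by $g$ we have $\gamma=0$, and the vanishing of the square says that $D_1$ is holomorphic in $z_1$. Repeat this with the other coordinates of $X$. The last assertion is the local criterion of flatness.

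(2) Apply the same procedure to the coordinates of $T$, with $X$ as a compact space of parameters.

(3) We first prove uniqueness near $\{t_0\}\times C$, for any compact $C\subseteq X$. The morphisms between the two families, holomorphic in $t$, form a bounded complex of soft sheaves on $\{t_0\}\times C$. By (1) its cohomology sheaves are the $\mathcal Ext^j(\cE,\cE)$. These vanish for $j<0$, so the identity of $\cE$ is induced by a closed element $g$ of degree zero. For the same reason $g(t_0)=1+d\kappa$ for some $\kappa$. Subtracting from $g$ the differential of $\kappa$ in the complex of morphisms, we get $g(t_0)=1$.

Near a point of $X$, by (1), $(V,D)$ is the sum of a free resolution and a split exact complex. The resolution lifts to one of $\cE$ by flatness, so $\alpha$ exists locally. Solutions near two compact sets can be glued: take $g$ near their intersection, and conjugate one solution by $1+\chi(g-1)$, where $\chi$ is a cut-off function on $X$ equal to $1$ near the intersection. Finitely many such steps cover $X$.
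\end{proof}

\subsection{Local models}

For every stable sheaf $F$ with reduced polynomial $p$, fix a representative $V_F$ in degrees $\le0$ and a Hermitian metric on it. Let $y=\bigoplus F_i\otimes W_i$ be a polystable sheaf with reduced polynomial $p$, where the $F_i$ are distinct and the $W_i$ are Hermitian vector spaces. Put
$$V=\bigoplus V_{F_i}\otimes W_i,\qquad L=L(V,V),\qquad G=\prod GL(W_i),$$
and let $K\subset G$ be the unitary subgroup. Let $\Pi$ be the harmonic projection, and $H$ the composition of $d^*$ with the Green operator. Both act only on the first factors of
$$L=\bigoplus L(V_{F_i},V_{F_j})\otimes\Hom(W_i,W_j).$$
Thus $R=\Pi L^1$ is the space of representations on $(W_i)$ of the quiver with $\dim\Ext^1(F_i,F_j)$ arrows from $i$ to $j$.

For $s\in R$ put $\alpha_1=s$, $\alpha_j=-H\sum_{0<i<j}\alpha_i\alpha_{j-i}$ and $\alpha(s)=\sum\alpha_j$. Kuranishi's argument applies to $L$ as it does for a vector bundle (compare \cite{We}), and gives the following.
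\begin{itemize}
\item The series converges on a ball $|s|<\eps$, with $H\alpha(s)=0$ and $\Pi\alpha(s)=s$.
\item The element $\alpha(s)$ solves $d\alpha+\alpha^2=0$ if and only if $\Pi(\alpha(s)^2)=0$.
\item Every small solution $\alpha$ is conjugate, by a unique small element of $1+d^*L^1$, to some $\alpha(s)$. This element and $s$ depend holomorphically on $\alpha$.
\end{itemize}

The series commutes term by term with homomorphisms of representations. So it converges on $G\cdot\{|s|<\eps\}$, which by the Kempf--Ness theorem is the preimage of an open subset of $R/\!\!/G$. Let $U_y=U_y(\eps)$ be the analytic subset of this set where $\Pi(\alpha(s)^2)=0$. Its image $M_y\subseteq R/\!\!/G$ is a complex space whose holomorphic functions are the invariant ones on $U_y$ \cite{Sn}. The points of $M_y$ are the semisimple representations in $U_y$, up to isomorphism.

\begin{prop}\label{prop:local}
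The following hold for $\eps$ small enough.
\begin{enumerate}
\item The map $\alpha$ defines a $G$-equivariant flat family of semistable sheaves $E_s$, $s\in U_y$, which is complete at every point.
\item Given a second polystable sheaf $y'$ with reduced polynomial $p$, the map $\Hom(s,s')\to\Hom(E_s,E_{s'})$ is bijective for $s\in U_y$ and $s'\in U_{y'}$. Here $\eps$ depends on $y$ and $y'$.
\item The non-zero subrepresentations of $s\in U_y$ correspond bijectively to the subsheaves of $E_s$ with reduced polynomial $p$.
\end{enumerate}
\end{prop}

\begin{proof}
By equivariance we may suppose $|s|,|s'|<\eps$.

(1) Use Lemma \ref{lem:fam}(1) and (T2). For completeness at $s$, apply Lemma \ref{lem:fam}(3) to $(V,D+\alpha(s))$, and then the third property above.

(2) Now let $L=L(V,V')$, and let $d_1$ be its differential deformed by $\alpha=\alpha(s)$ and $\alpha'=\alpha(s')$. Put $\mathfrak h=\bigoplus1\otimes\Hom(W_i,W_i')$. As $H^{-1}(L)=0$ and $H^0(L)=\mathfrak h$, the decompositions
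$$L^{-1}=d^*L^0\oplus d_1d^*L^{-1},\qquad L^0=\mathfrak h\oplus d^*L^1\oplus d_1d^*L^0$$
hold in Sobolev completions for $s=s'=0$, hence for small $s,s'$. So a morphism $E_s\to E_{s'}$ has a unique closed representative $c+f$ with $c\in\mathfrak h$ and $f\in d^*L^1$. Apply $H$ to $d_1(c+f)=0$. Since $H(\alpha'c-c\alpha)=0$, we get
$$f+H(\alpha'f-f\alpha)=0,$$
so $f=0$. Then $\alpha'c=c\alpha$, and applying $\Pi$ gives $s'c=cs$.

(3) Fix $\eps_0$ for which (1) and (2) hold for all direct summands of $y$. Subrepresentations and quotients of $s$ lie in the corresponding sets $U_{y'}(\eps_0)$, and $s\mapsto E_s$ is exact. Conversely, by (T1) the subsheaves in question are parametrized by a space proper over $U_y$. Those over $0$ are direct summands $y'$ of $y$. By completeness and properness, for small $s$ each of them is isomorphic to some $E_{s'}$ with $s'\in U_{y'}(\eps_0)$. By (2) its inclusion in $E_s$ comes from a map $s'\to s$, which is injective by exactness.
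\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}(1)]
Let $y\in M$. By Proposition \ref{prop:local}, the Jordan--H\"older filtrations of $s$ and $E_s$ correspond, and $M_y$ injects into $M$. A semistable sheaf degenerates to its graded object. So by completeness $U_y$ contains every sheaf whose class is in $M_y$.

For any flat family over $T$, it follows that the preimage of $M_y$ is open in $T$ and maps holomorphically to $M_y$. Applied to $T=U_{y'}$, this shows that the charts have open overlaps and holomorphic transition maps. If $y\neq y'$, small charts around them are disjoint by Proposition \ref{prop:local}(2), since the dimension vectors differ. So $M$ is Hausdorff. The universal property follows from that of the quotients $U_y\to M_y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}(2)]
Fix $x\in X$. Let $\widehat M$ be the set of isomorphism classes of pairs $(E,\phi)$, where $E$ is semistable with Chern character $v$, and $\phi:E\to\C_x^{\,r}$ is non-zero on every subsheaf with reduced polynomial $p$. Such pairs have no automorphisms, and every polystable sheaf admits such a $\phi$.

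Over $U_y$, a map $\phi$ is a linear map $V^0_x\to\C^r$ which kills the image of $V_x^{-1}$ under $D+\alpha(s)$. So it is a collection of maps from the $W_i$ to fixed vector spaces, subject to analytic equations. The condition on $\phi$ says that these maps kill no non-zero subrepresentation.

This is King's stability \cite{Ki} for the quiver with one more vertex, of dimension one, and the character $\prod\det^{-\rk F_i}$. There are no strictly semistable points, and $G$ acts freely. The quotient is therefore projective over $M_y$ and carries a flat family $\cE$. The line bundle $(\det\cE|_{x})^{-1}$, which corresponds to this character, is relatively ample. By completeness and the absence of automorphisms, these quotients and families glue.
\end{proof}

\subsection{The tautological classes}

We recall the following from \cite{BSW}.
\begin{itemize}
\item[(B1)] A superconnection has a convex set of \emph{generalized metrics}, which contains the Hermitian metrics on $V$ and is transported by isomorphisms. Each such $h$ defines an adjoint $D'$ and a closed real form $\ch(D,h)$, which is a sum of $(j,j)$-forms. Up to powers of $2\pi i$, it is $\Str\exp(-(D+D')^2)$. Along a path of metrics its derivative is $dd^c\vartheta$, where the real form $\vartheta$ is, up to similar constants, $\Str(h^{-1}\dot h\exp(-(D+D')^2))$.
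\item[(B2)] On compact manifolds, the class $\ch_{BC}$ of this form is defined on the Grothendieck group of coherent sheaves. It commutes with pull-backs and tensor products, and satisfies the Riemann--Roch--Grothendieck formula for all holomorphic maps.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:space}(3)]
Let $\eta=\eta_j$. Then $\int\ch(E)\eta=0$ whenever $E$ has reduced polynomial $p$. For a superconnection with a metric $h$ on $T\times X$, where $T$ is a manifold, let $\theta(h)$ be the $(1,1)$-part of $\pi_*(\ch(D,h)\eta)$. For two metrics on a superconnection over $X$, let $b(h_1,h_0)$ be the integral of $\int_X\vartheta\wedge\eta$ along the segment from $h_0$ to $h_1$. By (B1),
\begin{equation}\label{eq:anomaly}
\theta(h_1)-\theta(h_0)=dd^c\,b(h_{1,t},h_{0,t}).
\end{equation}

\emph{Step 1: $b$ is a cocycle.} On $\mathbb P^1\times X$ use the metrics $h_0$, $h_1$ and $(1-\chi)h_0+\chi h_2$, where $\chi:\mathbb P^1\to[0,1]$ is smooth and onto. By \eqref{eq:anomaly} the cyclic sum of the three values of $b$ is harmonic on $\mathbb P^1$. It vanishes where $\chi=0$, hence everywhere. So $b(h_2,h_0)=b(h_2,h_1)+b(h_1,h_0)$.

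\emph{Step 2: automorphisms.} From now on we only consider superconnections on $X$ representing zero or a semistable sheaf $E$ with reduced polynomial $p$. Let $g$ be an automorphism of one of them. By Step 1, the number $I=b(g^*h,h)$ does not depend on $h$. We claim that $I=0$.

Form the family with monodromy $g$ over the Hopf surface $(\C^2\setminus0)/(z\sim2z)$, and choose a metric $(h_z)$ on it. We can filter $E$ so that $g$ acts by scalars on the quotients $E'$, and these have reduced polynomial $p$. The corresponding families are of the form $\mathcal L\boxtimes E'$ with $\mathcal L$ a line bundle, and their classes are $c_1(\mathcal L)\int\ch(E')\eta=0$. By (B2), the form $\theta$ is then $dd^c$-exact on the Hopf surface.

On $\C^2\setminus0$ we have $\theta=dd^cb(h_z,h)$. So we obtain a pluriharmonic function $u$ on $\C^2\setminus0$ with $u(2z)-u(z)=I$. It extends across $0$ by Hartogs' theorem, and therefore $I=0$.

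\emph{Step 3: a primitive of $b$.} Consider quadruples $(V,D,h,c)$ with $c\in\R$, up to isometric isomorphism and the relation $(h_1,c)\sim(h_0,c+b(h_1,h_0))$. They form a commutative monoid under direct sum. By Steps 1 and 2 the subgroup $\R$ acts freely on it, and so injects into its Grothendieck group. Being divisible, $\R$ is a direct summand. We get a real function $B(V,D,h)$ which is additive, is invariant under isometric isomorphisms, and satisfies
$$B(V,D,h_1)-B(V,D,h_0)=b(h_1,h_0).$$
No continuity in $D$ is claimed for $B$, and none will be needed.

\emph{Step 4: local potentials.} Fix $(V,D)$ and a Hermitian metric $h$. We construct a real-analytic function $\psi$ on $L^1$ such that $\theta(h)=dd^c\psi(\alpha)$ for every family $\alpha$ over a manifold $T$. Let $\alpha'$ be the adjoint of $\alpha$, and let
$$\mathbb A=d_T+D+D'+u\alpha+w\alpha',\qquad (u,w)\in[0,1]^2 .$$
Take the Chern character form of $\mathbb A+d_{u,w}$, multiply it by $\eta$ and integrate over $X$. Its part of degree two is a closed form
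$$\theta_{u,w}+du\wedge a+dw\wedge a'+c\,du\wedge dw .$$

Give weight $1$ to antiholomorphic differentials, weight $-1$ to holomorphic ones, and weight $j$ to endomorphisms of degree $j$. For $w\in\{0,1\}$, the part of $\mathbb A$ of weight $-1$ has square zero. Then $\Str(\alpha\exp(-\mathbb A^2))$ has weights $\geq1$, so $a$ is of type $(0,1)$. Likewise $a'$ is of type $(1,0)$ for $u\in\{0,1\}$. Closedness gives $d_Tc=\partial_wa-\partial_ua'$ and $d_Ta=\partial_u\theta_{u,w}$. For $C=\iint c\,du\,dw$ we deduce
$$\bar\partial C=\int_0^1(a|_{w=1}-a|_{w=0})\,du,\qquad \partial\bar\partial C=\theta_{1,1}-\theta_{0,1}-\theta_{1,0}+\theta_{0,0}.$$
The last three terms vanish, being $(1,1)$-forms in which either no $dt$ or no $d\bar t$ occurs. So we may take $\psi=\mathrm{Im}\,C$.

\emph{Step 5: comparison of two families.} For a family over any complex space $T$, put
$$m(t)=B(V,D+\alpha(t),h)-\psi(\alpha(t)).$$
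We claim that $m-m'\in PH$ if two families define isomorphic sheaves. Near a point $t_0$, add constant contractible summands and apply Lemma \ref{lem:fam}(3). This gives
$$m-m'=b(h,g(t)^*h')-\psi+\psi'+\text{constant}.$$
So $m-m'=\tilde u(t,\bar t)$ with $\tilde u$ holomorphic, and by \eqref{eq:anomaly} this function is pluriharmonic on the regular part of $T$. For each local irreducible component $T_1$ at $t_0$, the mixed derivatives of $\tilde u$ vanish on the diagonal of $T_1^{reg}\times\overline{T_1^{reg}}$, hence on all of it. Therefore
$$m-m'=2\,\mathrm{Re}\,\tilde u(t,\bar t_0)-\tilde u(t_0,\bar t_0),$$
which proves the claim.

\emph{Step 6: descent.} Shrink the charts $M_y$ so that they are connected, and let $m_y$ be the function $m$ on $U_y$. By Step 5, $m_y(gs)-m_y(s)$ is pluriharmonic on $G\times U_y$, and it vanishes for $g\in K$. Its holomorphic derivatives in $s$ are holomorphic in $g$, so they vanish identically. As it is zero for $s=0$, the function $m_y$ is $G$-invariant. Its values at semisimple points define a function on $M_y$, which we denote in the same way.

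We need a choice of $B$ for which $m_y$ is constant on the fibres of $U_y\to M_y$. By Step 5 and $G$-invariance, it is enough to correct all the functions $m$ by one function of the isomorphism class of the sheaf. For a semistable sheaf $E$ with class in $M_y$, put $o(E)=m_y(E)-m_y(\mathrm{gr}\,E)$. The difference $m_y-m_{y'}$ is continuous in families, so it takes the same value at $E$ and at its degeneration $\mathrm{gr}\,E$. Hence $o(E)$ does not depend on $y$. We subtract $o$ from $B$ and from all the functions $m$. This does not change their differences.

Now $m_y-m_{y'}$ is a section of $PH$ on $M_y\cap M_{y'}$. To see this at a point $y''$, write it near $0\in U_{y''}$ as the real part of a holomorphic function, and average over the compact group. We let $\lambda_j$ be the class of the cocycle $m_{y'}-m_y$.

Finally let $T$ be a compact manifold, and represent $\cE$ by a superconnection on $T\times X$ with a metric $h$. By Lemma \ref{lem:fam}(2), \eqref{eq:anomaly} and Step 5, the functions $B(V_t,D_t,h_t)-m_y(f(t))$ are smooth potentials of $\theta(h)$. Hence $\theta(h)$ represents $f^*\lambda_j$.
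\end{proof}

\section{Criterion for K\"ahlerness}

\subsection{Harmonic currents}

Let $Y$ be a compact complex space with a Hermitian form $\omega_Y$. The unit vectors $\xi$ of the Zariski tangent spaces form a compact space. A real $(1,1)$-form $\theta$ defines a continuous function $\theta(\xi)$ on it, normalized so that $\omega_Y(\xi)=1$.

\begin{defn}
A \textbf{harmonic current} is a finite positive measure $S$ on this space such that $\int dd^c\varphi\,dS=0$ for every smooth function $\varphi$ on $Y$. Harmonic currents form a cone $\cH(Y)$. We call $S\ne0$ \textbf{extremal} if it spans an extremal ray, and \textbf{generic} if it has no mass over any proper closed analytic subset.
\end{defn}

We write $\langle S,\theta\rangle=\int\theta\,dS$. This defines a pairing with $H^1(Y,PH)$. Harmonic currents can be pushed forward by holomorphic maps, and those of mass one form a weakly compact convex set.

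\begin{proof}[Proof of Theorem \ref{thm:crit}]
Let $\theta$ represent $\lambda$. If some $\theta+dd^c\varphi$ is positive on all unit vectors, its potentials are strictly plurisubharmonic, as one sees in minimal local embeddings. Otherwise the affine space of these functions misses the open cone of positive continuous functions. The Hahn--Banach theorem then gives a probability measure $S$ with $\langle S,\theta+dd^c\varphi\rangle\le0$ for all $\varphi$. So $S\in\cH(Y)$ and $\langle S,\lambda\rangle\le0$.
\end{proof}

\subsection{Cutting and lifting}

The cut-off arguments below are familiar on manifolds (see \cite{DS}). Let $A\subseteq Y$ be closed and analytic. Choose local systems of generators $f_j$ of its ideal and cut-off functions $\chi_j$, and put $\ell=\log\sum\chi_j^2|f_j|^2$. Locally, $e^\ell$ is the squared norm of a holomorphic vector for a smooth Hermitian metric. Hence $dd^c\ell\geq-C\omega_Y$ on $Y\setminus A$. We may suppose $\ell\le0$.

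\begin{lem}\label{lem:cut}
\begin{enumerate}
\item Let $S$ be a finite positive measure over $Y\setminus A$ which annihilates $dd^c\varphi$ for all $\varphi$ with compact support in $Y\setminus A$. Then $S\in\cH(Y)$.
\item An extremal $S\in\cH(Y)$ is a generic element of $\cH(Y')$ for some irreducible analytic subset $Y'$.
\item Let $S$ be extremal and generic, and let $\varphi$ be a bounded smooth real function on $Y\setminus A$, with $A\neq Y$. If $\partial\varphi(\xi)=0$ and $dd^c\varphi(\xi)=0$ for $S$-almost all $\xi$, then $\varphi$ is constant $S$-almost everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\tau$ be smooth, convex and non-decreasing, zero on $(-\infty,-1]$, with $\tau(0)=1$. Put $\tau_j=\tau(\ell/j)$. Then $dd^c\tau_j\geq-C'\omega_Y/j$ and $\int dd^c\tau_j\,dS=0$, so $\int|dd^c\tau_j|\,dS\to0$. Testing with $\tau_j^2$ gives $\int|\partial\tau_j|^2dS\to0$. For $\varphi$ smooth on $Y$ we conclude that
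$$0=\int dd^c(\tau_j\varphi)\,dS\longrightarrow\int dd^c\varphi\,dS.$$

(2) By (1), the parts of $S$ over $Y\setminus A$ and over $A$ are harmonic. So one of them is zero. If $S$ lies over $A$, testing with $e^\ell$ shows that almost all $\xi$ are tangent to $A$, so $S\in\cH(A)$. Take the smallest such $A$.

(3) By (1), the measures $(C\pm\varphi)S$ are harmonic for large $C$, and their sum is $2CS$.
\end{proof}

In particular, for $S$ as in (3), a holomorphic map $g$ from $Y\setminus A$ to a complex space is constant almost everywhere as soon as $dg(\xi)=0$ for almost all $\xi$.

\begin{lem}\label{lem:pair}
Let $S\in\cH(Y)$ be generic.
\begin{enumerate}
\item If $A\ne Y$, and $u$ is smooth and bounded above on $Y\setminus A$ with $dd^cu\geq-C\omega_Y$, then $\int dd^cu\,dS\le0$.
\item Let $Y$ be a manifold, $\Theta$ a closed real $(1,1)$-current, and $\gamma$ a continuous form with $\Theta\geq\gamma$. Then $\langle S,[\Theta]\rangle\geq\langle S,\gamma\rangle$.
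\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $u_\delta=u+\delta\ell$. Let $\tau$ be smooth, convex and non-decreasing, constant near $-\infty$, and equal to the identity on $[-j,\infty)$. Then $\tau(u_\delta)$ is smooth on $Y$, so
$$0=\int dd^c\tau(u_\delta)\,dS\geq\int\tau'(u_\delta)\,dd^cu_\delta\,dS.$$
Let $j\to\infty$, using Fatou's lemma, and then let $\delta\to0$.

(2) By Demailly's regularization theorem \cite{De2}, the class $[\Theta]$ contains, for every $\delta>0$, a current $\geq\gamma-\delta\omega_Y$ which is smooth outside a proper analytic subset. Apply (1) to its potential.
\end{proof}

If $\Theta\geq0$ is smooth on an open set $O$, then (2) gives $\langle S,[\Theta]\rangle\geq\int_O\Theta\,dS$.

\begin{lem}\label{lem:lift}
Let $S\in\cH(Y)$ be generic, and let $f:T\to Y$ be a surjective morphism from a compact connected manifold. Suppose that $f$ is a composition of blow-ups, or that $Y$ is smooth and $f$ is projective. Then there is $S'\in\cH(T)$ with $\langle S',f^*\theta\rangle=\langle S,\theta\rangle$ for all $(1,1)$-forms $\theta$. In the first case $S'$ is generic.
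\end{lem}

\begin{proof}
Let $e=\dim T-\dim Y$. Choose a curvature form $\beta$ of a relatively ample line bundle such that $\kappa=\beta+Cf^*\omega_Y$ is positive. Over a dense Zariski open set $Y^0$ where $f$ is a submersion of manifolds, put
$$S'=f^*S\wedge\kappa^e=f^*S\wedge\beta^e+eC\,f^*(S\wedge\omega_Y)\wedge\beta^{e-1}.$$
This current is positive. It is $dd^c$-closed, because $S\wedge\omega_Y$ has top degree. Its direct image is a positive constant multiple of $S$, and its mass is $\int_{Y^0}(f_*\beta^{e+1}+C'\omega_Y)\,dS$.

On $Y^0$ we have $f_*\beta^{e+1}=\theta+dd^cu\geq-C'\omega_Y$, with $\theta$ smooth on $Y$ and $u$ bounded above. In the first case this holds because the line bundle can be taken to be $\mathcal O(-E)$, with $E$ effective and lying over $Y\setminus Y^0$. In the second case it holds because $f_*\beta^{e+1}$ is a closed current $\geq-C'\omega_Y$ on the manifold $Y$. The mass is therefore finite by Lemma \ref{lem:pair}(1). Represent $S'$ by a measure, rescale it, and apply Lemma \ref{lem:cut}(1).
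\end{proof}

\section{K\"ahlerness of moduli spaces of semistable sheaves}

We prove Theorem \ref{thm:pos} by contradiction.

\subsection{The choice of a family and of a current}

The polynomials $\lambda(S)$, for $S\in\cH(Y)$ of mass one, form a compact set. Minimizing their coefficients one after the other, we find a smallest element $\mathbf m$. Suppose that $\mathbf m\le0$.

For a morphism $f:T\to Y$ of compact spaces, call $S\in\cH(T)$ \emph{minimal} if $f_*S\neq0$ and $\lambda(f_*S)=\langle S,f^*\omega_Y\rangle\,\mathbf m$. The difference of the two sides is linear and continuous in $S$, and is always $\geq0$. So it vanishes on a closed face of $\cH(T)$. By the Krein--Milman theorem, if there is a minimal current, there is an extremal one.

A \emph{test family of length $l$} consists of:
\begin{itemize}
\item a compact connected manifold $T$, with a flat family $\cE$ of semistable sheaves whose classifying map $f$ has values in $Y$;
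\item a filtration of $\cE$ with $l$ quotients, which are flat over $T$ and whose fibres have positive rank and slope $\mu$;
\item a minimal $S\in\cH(T)$.
\end{itemize}

Test families of length one exist. Indeed, an extremal minimal current on $Y$ is generic on some irreducible $Y'$ by Lemma \ref{lem:cut}(2). By Lemma \ref{lem:lift} it lifts to a resolution $Y''$ of $Y'$. It then lifts to a resolution of a component of $\widehat M\times_MY''$ which dominates $Y''$.

\emph{We fix a test family with $l$ maximal, then with $\dim T$ minimal, and with $S$ extremal.} Our aim is to show that $f$ is constant, which contradicts $f_*S\neq0$.

\begin{lem}\label{lem:choice}
The current $S$ is generic. The general fibres of the quotients of the filtration are slope-stable modulo torsion.
\end{lem}

\begin{proof}
If $S$ were not generic, Lemmas \ref{lem:cut}(2) and \ref{lem:lift} would give a test family of length $l$ over a resolution of a proper subvariety of $T$.

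Suppose that the second assertion fails for a quotient $\cG$. By (T2), applied to a flattening \cite{Hi} of $\cG$ modulo torsion, the general $G_t$ has a torsion-free quotient of slope $\mu$ and smaller positive rank. By (T1) and Baire's theorem, some compact irreducible component $Q$ of the relative Douady space dominates $T$ and has such a quotient as its general member.

A torsion-free quotient is determined by its fibres at a dense set of points of $X$. So the fibres at finitely many suitable points define a generically finite meromorphic map from $Q$ to a product of relative Grassmannians over $T$. By Stein factorization and Hironaka's Chow lemma \cite{Hi}, $Q$ has a smooth modification which is projective over $T$. Lifting $S$ to it gives a test family of length $l+1$, a contradiction.
\end{proof}

\subsection{Degrees with respect to the current}

For a coherent sheaf $\cW$ on $T$ put $\deg\cW=\langle S,c_1(\det\cW)\rangle$. Effective divisors have degree $\geq0$ by Lemma \ref{lem:pair}. Call a proper analytic subset of $T$ \emph{null} if its components of codimension one have degree zero.

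The slope $\deg/\rk$ defines stability for torsion-free sheaves on $T$, with the same formal properties as for a movable curve class \cite{GKP}. We need two of them.

First, \emph{every non-zero torsion-free $\cW$ has a stable saturated subsheaf whose slope is maximal among all subsheaves.} Indeed, filter $\cW$ by saturated subsheaves so that the quotients have no subsheaves of intermediate rank. This shows that the slopes of subsheaves have a finite supremum. Consider the largest rank in which the supremum is approached. Two distinct saturated subsheaves of this rank, with slopes close to the supremum, would have a sum of larger rank with the same property. So the supremum is attained, and we take a saturated subsheaf of smallest rank which attains it.

Second, \emph{in the quotient of $\mathrm{Coh}(T)$ by the sheaves with null support, the semistable sheaves of a given slope form an abelian category, in which a stable sheaf is simple and has only scalar endomorphisms.} Only the last point needs proof. A coefficient $g$ of the characteristic polynomial of an endomorphism is a meromorphic function with null polar divisor. The pull-back by $g$ of the Fubini--Study form is a positive current in the class of this divisor. So $dg(\xi)=0$ almost everywhere, by Lemma \ref{lem:pair}. By Lemma \ref{lem:cut}(3) and genericity, $g$ is constant. The endomorphisms thus form a division algebra algebraic over $\C$.

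For a coherent sheaf $\cF$ on $T\times X$, let $P_\cF$ be the Hilbert polynomial of its general fibre, and put
$$\Phi_\cF(k)=\big\langle S,\pi_*(\ch_{BC}(\cF)e^{k\omega}\td_X)^{1,1}\big\rangle,\qquad \deg\cF=\deg(\det\cF|_{T\times\{x\}}).$$
The last expression is a pluriharmonic function of $x$, hence a constant. These three invariants are additive. We have $\Phi_{\cW\boxtimes F}=\deg(\cW)P_F$, and
\begin{equation}\label{eq:neg}
\deg(\cE)\,p-\Phi_\cE=\lambda(f_*S)\le0 .
\end{equation}

\begin{lem}\label{lem:RR}
Let $\cF$ be a coherent sheaf on $T\times X$.
\begin{enumerate}
\item If its support has codimension $\geq n+1-e$, then $\Phi_\cF$ has degree $\le e$. The coefficient of $k^e$ is
$$\frac1{e!}\sum_Zm_Z\,\langle S,\pi_*([Z]\wedge\omega^e)\rangle,$$
where $\sum m_ZZ$ is the cycle of $\cF$ in that codimension. Every term is $\geq0$. If $Z$ dominates $T$ and its term vanishes, then $Z=T\times Z_0$.
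\item If the support does not dominate $T$, then $\Phi_\cF\geq0$. Equality holds only if the support lies over a null set.
\item If $\cF$ is a sheaf on $T\times Z$, with $Z\subseteq X$ reduced and irreducible of dimension $e$, then $\Phi_\cF$ has degree $\le e$. The coefficient of $k^e$ is $\deg(\cF|_{T\times\{z\}})\int_Z\omega^e/e!$, for general $z\in Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Filter $\cF$ by sheaves on irreducible reduced subvarieties, of the form $Z$, $A\times X$ and $T\times Z$ respectively. Let $\nu$ be a resolution of such a subvariety, taken as a product in the last two cases. A sheaf on the subvariety differs from its image under $R\nu_*\nu^*$ by sheaves on smaller subvarieties of the same form. Induction and the Riemann--Roch formula of (B2) give the formulas in (1) and (3).

In (2) the same argument shows that a sheaf on $A\times X$ contributes zero if $A$ has codimension $\geq2$. If $A$ is a divisor, it contributes $\deg\mathcal O(A)$ times the Hilbert polynomial of its general fibre over $A$.

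It remains to study the terms in (1). The current $\Theta=\pi_*([Z]\wedge\omega^e)$ is closed and positive, so its term is $\geq0$. Suppose that $Z$ dominates $T$ and that the term is zero. Resolving $Z$, we see that $\Theta$ is smooth on a dense Zariski open set. There $\Theta(\xi)$ is a positive multiple of the squared $L^2$ norm of the normal field along $Z_t$ induced by $\xi$. By Lemma \ref{lem:pair} this field vanishes for almost all $\xi$, which means that $(\xi,0)$ is tangent to $Z$.

For $g\in C^\infty(X,\R)$, consider the bounded function $\varphi(t)=\int_{Z_t}g\,\omega^{e-1}$. The forms $\partial\varphi$ and $dd^c\varphi$ are fibre integrals of forms pulled back from $X$, so they vanish on such $\xi$. By Lemma \ref{lem:cut}(3), $Z_t$ equals a fixed $Z_0$ for almost all $t$. The set of $t$ with $Z_0\subseteq Z_t$ is analytic, so by genericity it is all of $T$.
\end{proof}

\subsection{The leading coefficient}

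Put
$$\Delta(\cF)=\mu\deg\cF-\langle S,\pi_*(\ch_2(\cF)\,\omega^{n-1})\rangle .$$
This is $(n-1)!$ times the coefficient of $k^{n-1}$ in $\deg(\cF)p-\Phi_\cF$. So $\Delta(\cE)\le0$ by \eqref{eq:neg}.

\begin{prop}\label{prop:WP}
Let $\cG$ be a reflexive sheaf on $T\times X$ whose general fibre is slope-stable of slope $\mu$. Then $\Delta(\cG)\geq0$. If equality holds, there is a slope-stable reflexive sheaf $F$ on $X$, of slope $\mu$, with $\pi_*\mathcal Hom(F,\cG)\neq0$.
\end{prop}

\begin{proof}
\emph{Step 1: Hermite--Einstein metrics.} The singular set $\Sigma$ of $\cG$ has codimension $\geq3$. Let $\sigma:\mathcal X\to T\times X$ be a composition of blow-ups over $\Sigma$ such that $\mathcal X$ is smooth and $\widetilde\cG=\sigma^*\cG/\text{torsion}$ is locally free. Put $\rho=\pi\sigma$. By (B2), $\sigma_*\ch_j(\widetilde\cG)=\ch_j(\cG)$ for $j\le2$.

Choose a closed $(1,1)$-form $\Omega$ on $\mathcal X$ with $\Omega+C\rho^*\omega_T>0$, and put $\Omega_\eps=\sigma^*\omega+\eps\Omega$. Let $T^0$ be a dense Zariski open set over which $\rho$ is a submersion and $\cG$ is flat, with slope-stable reflexive fibres, and over which the fibres of $\Sigma$ have codimension $\geq3$.

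The set $T_\eps\subseteq T^0$ where $\widetilde G_t$ is slope-stable for $\Omega_\eps$ is Zariski open by (T2). Every $t\in T^0$ belongs to it for small $\eps$. Indeed, the slopes of the subsheaves of $G_t$ of smaller rank stay away from $\mu$, since the saturated ones with slope bounded below form a bounded set \cite{To}. On the other hand, the degrees of the subsheaves of $\widetilde G_t$ against the forms $\sigma^*\omega^j\wedge\Omega^{n-1-j}$ are bounded above, by the Chern--Weil formula.

For $t\in T_\eps$, the bundle $\widetilde G_t$ has a Hermite--Einstein metric $h_\eps$ \cite{UY}. Locally it can be chosen smoothly in $t$. Let $\gamma_\eps$ be the slope of $\widetilde G_t$ divided by $\int_{\mathcal X_t}\Omega_\eps^n$. For a metric $h$ with curvature $\mathbb F_h$ on the total space, put
$$\mathsf c(h)=-\tfrac12\tr\big(\tfrac i{2\pi}\mathbb F_h-\gamma_\eps\Omega_\eps\big)^2,\qquad \Theta(h)=\rho_*(\mathsf c(h)\wedge\Omega_\eps^{n-1}).$$

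Let $\hat\xi$ be the lift of $\xi$ which is $\Omega_\eps$-orthogonal to the fibre, and let $\nu_\eps(\xi)$ be the restriction to the fibre of $\iota_{\hat\xi}\mathbb F_{h_\eps}$. Splitting the forms into horizontal and vertical parts gives three terms in $\Theta(h_\eps)(\xi)$.
\begin{itemize}
\item The mixed part of the curvature gives $c\|\nu_\eps(\xi)\|^2_{L^2}$, where $c>0$ depends only on $n$.
\item The horizontal part gives zero, by the Hermite--Einstein equation.
\item For $n\geq2$, the remaining term is $n-1$ times the integral of $\Omega_\eps(\hat\xi)$ against $\mathsf c(h_\eps)\wedge\Omega_\eps^{n-2}$.
\end{itemize}
On a fibre, the last form is a positive multiple of the energy density of the primitive form $\frac i{2\pi}\mathbb F_{h_\eps}-\gamma_\eps\Omega_\eps$. Its integral is topological, hence bounded. Also $\Omega_\eps(\hat\xi)\geq-C\eps$. Therefore
\begin{equation}\label{eq:WP}
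\Theta(h_\eps)(\xi)\geq c\|\nu_\eps(\xi)\|^2-C'\eps .
\end{equation}

\emph{Step 2: extension to $T$.} We argue as in \cite{Te,BiS}. Fix a smooth metric $h_0$ on $\widetilde\cG$ over all of $\mathcal X$. Then $\Theta(h_\eps)=\Theta(h_0)+dd^c\mathcal M$ on $T_\eps$, where $\mathcal M(t)$ is Donaldson's functional of $h_\eps$ relative to $h_0$. Hermite--Einstein metrics minimize this functional, so $\mathcal M\le0$.

Outside an analytic subset of $T$ of codimension two, $\rho$ is equidimensional, and there the current $\Theta(h_0)$ has continuous potentials. Indeed, locally on $T$ it lies between $\pm\rho_*\kappa^{n+1}$ for a K\"ahler form $\kappa$, and $\rho_*\kappa^{n+1}$ has continuous potentials \cite{Va1}. By the extension theorems for plurisubharmonic functions, $\Theta(h_\eps)$ extends to a closed current $\geq-C'\eps\omega_T$ on $T$, in the class of $\Theta(h_0)$.

The pairing of this class with $S$ tends to $\Delta(\cG)$ as $\eps\to0$. Lemma \ref{lem:pair}(2), \eqref{eq:WP} and Fatou's lemma give, along a sequence $\eps\to0$,
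$$\Delta(\cG)\geq c\int_{T^0}\liminf\|\nu_\eps(\xi)\|^2\,dS\geq0 .$$

From now on suppose $\Delta(\cG)=0$. Then for almost all $\xi$ we have $\|\nu_\eps(\xi)\|\to0$ along a subsequence. Fix such a $\xi$, at a point $t$, and put $F=G_t$ and $X_0=X\setminus\Sigma_t$.

\emph{Step 3: along a further subsequence, and after rescaling, $h_\eps$ is locally uniformly equivalent to $h_0$ on $X_0$.} On $\mathcal X_t$, the functions $u^\pm=\log\tr(h_0^{-1}h_\eps)^{\pm1}$ satisfy
$$(dd^cu^\pm+C\Omega)\wedge\Omega_\eps^{n-1}\geq0,$$
and this measure has bounded mass. Let $c^\pm$ be a median of $u^\pm$ on a fixed ball of $X_0$. Integrating by parts against a bounded function of $u=u^\pm-c^\pm$, we obtain
$$\int(1+|u|)^{-1-\delta}|du|^2\le C_\delta\qquad(\delta>0).$$
Take $\delta$ small, and apply the Sobolev--Poincar\'e inequality on relatively compact domains of $X_0$ to $(1+\max(\pm u,0))^{(1-\delta)/2}$. This bounds $u$ in $L^1_{loc}(X_0)$. The mean value inequality then bounds it locally from above. Rescale $h_\eps$ so that $c^+=0$. It remains to bound $c^-$ from above.

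The curvatures on $\mathcal X_t$ are bounded in $L^2$. By Uhlenbeck compactness \cite{Na}, a subsequence of the connections converges smoothly, up to unitary gauge, outside a closed subset of $X_0$ of locally finite $(2n-4)$-dimensional measure. By \cite{BaS}, the limit defines a slope-polystable reflexive sheaf $F_\infty$ on $X$ of slope $\mu$.

The identity maps $(F,h_0)\to(F,h_\eps)$ are holomorphic and have squared norm $e^{u^+}$. So a subsequence converges to a non-zero holomorphic map, which extends to a morphism $F\to F_\infty$. By stability it is generically invertible. Hence $u^-$ is bounded on some open set, and $c^-$ is bounded.

\emph{Step 4: the Kodaira--Spencer class of $\xi$ in $\Ext^1(F,F)$ vanishes.} On $X_0$ this class is represented, up to sign, by $\iota_{(\xi,0)}\mathbb F_{h_\eps}$. On compact subsets of $X_0$ we have $\hat\xi\to(\xi,0)$ uniformly, and the curvature of the fibre is bounded in $L^2$. By Step 3 these representatives tend to zero in $L^2_{loc}$ for the fixed metric $h_0$. So under Serre duality the class is orthogonal to the image of
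$$H^{n-1}_c(X_0,\mathcal End(F)\otimes K_X)\longrightarrow\Ext^{n-1}(F,F\otimes K_X).$$

This map is onto provided that the groups $H^{n-1-q}(\Sigma_t,\mathcal Ext^q(F,F\otimes K_X))$ vanish, the sheaves being restricted topologically. For $q\geq1$ they do, because $F$ is reflexive, so that the sheaf has support of dimension $\le n-q-2$. For $q=0$, the set $\Sigma_t$ has dimension $\le n-3$. It therefore has a basis of neighbourhoods on which coherent cohomology vanishes in degrees $\geq n-2$ \cite{De1}.

\emph{Step 5: conclusion.} The family $\cG|_{T^0\times X}$ has a classifying map to a moduli space as in Theorem \ref{thm:space}. In the chart centred at $G_t$, its differential at $t$ is the Kodaira--Spencer map. By Step 4 and Lemma \ref{lem:cut}(3), $G_t$ is isomorphic to a fixed $F$ for almost all $t$. These $t$ are Zariski dense, so generic base change gives $\pi_*\mathcal Hom(F,\cG)\neq0$.
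\end{proof}

\subsection{A filtration with decreasing degrees}

A \emph{factor} is a non-zero quotient $\cG=\cE'/\cE''$, where $\cE''\subset\cE'$ are saturated subsheaves of $\cE$ whose general fibres are zero or have slope $\mu$.

By Lemma \ref{lem:choice}, a factor and its double dual both have filtrations whose quotients are torsion-free, with slope-stable general fibres of slope $\mu$. By Lemma \ref{lem:RR}(1), passing from a torsion-free sheaf to its double dual does not increase $\Delta$. So Proposition \ref{prop:WP} gives $\Delta(\cG)\geq\Delta(\cG^\vv)\geq0$. As $\Delta$ is additive and $\Delta(\cE)\le0$, we conclude that
\begin{equation}\label{eq:zero}
\Delta(\cG)=\Delta(\cG^\vv)=0\quad\text{for every factor }\cG .
\end{equation}

For a factor $\cG$, let $F_j$ run through the isomorphism classes of slope-stable reflexive sheaves of slope $\mu$ on $X$ for which
$$\cW_j=\pi_*\mathcal Hom(F_j,\cG^\vv)$$
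is non-zero. There is at least one, by \eqref{eq:zero} and Proposition \ref{prop:WP}. The sheaves $\cW_j$ are reflexive. Put $\cN=\bigoplus\cW_j\boxtimes F_j$.

\begin{lem}\label{lem:socle}
\begin{enumerate}
\item Every component of codimension two of the support of $\cG^\vv/\cG$ has the form $T\times Z$ or $A\times X$.
\item The evaluation map $\cN\to\cG^\vv$ is injective with saturated image.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A\subset T$ be a prime divisor, and let $t$ be a general point of $A$. Since $\cE'$ and $\cE''$ are saturated, we have inclusions $E''_t\subset E'_t\subseteq E_t$ of sheaves which are zero or have slope $\mu$. Now $E_t$ is slope-semistable. So $G_t$ has no torsion in codimension one, and is slope-semistable modulo torsion.

(1) The sheaf $\mathcal Tor_1(\cG^\vv/\cG,\mathcal O_{A\times X})$ embeds in $\cG|_{A\times X}$. So no component of codimension two maps onto $A$. Those which dominate $T$ are products, by \eqref{eq:zero} and Lemma \ref{lem:RR}(1). The others are products for reasons of dimension.

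(2) By (1) and the first paragraph, the fibre $(\cG^\vv)_t$ is torsion-free and slope-semistable of slope $\mu$. By left exactness, $\cW_j|_A$ embeds in $\pi_*\mathcal Hom(F_j,\cG^\vv|_{A\times X})$. Hence $W_{j,t}$ embeds in $\Hom(F_j,(\cG^\vv)_t)$. By Schur's lemma, $N_t\to(\cG^\vv)_t$ is injective, and its cokernel has no torsion in codimension one. The same holds for $t$ general in $T$, which also shows that there are finitely many $F_j$. So the evaluation map has full rank at the general point of every prime divisor of $T\times X$. As $\cN$ is reflexive, the claim follows.
\end{proof}

Let $a(\cG)$ be the largest slope of a subsheaf of one of the $\cW_j$.

\begin{lem}\label{lem:max}
For every factor we have $a(\cG)\geq\deg\cG/\rk\cG$.
\end{lem}

\begin{proof}
Let $\cG$ be a counterexample of smallest rank. Then $\deg\cN/\rk\cN\le a(\cG)$, so $\cG_1=\cG/(\cG\cap\cN)$ is a factor with $\deg\cG_1/\rk\cG_1>a(\cG)$. By the choice of $\cG$, the sheaf $\cG_1^\vv$ contains $\mathcal K=\cW\boxtimes F$, where $\cW$ is stable and reflexive of slope $>a(\cG)$, and $F$ is slope-stable and reflexive of slope $\mu$. The preimage $\cG'$ of $\mathcal K$ in $\cG^\vv$ is reflexive, and we have an exact sequence
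$$0\to\cN\to\cG'\to\mathcal K\to\mathcal R\to0,$$
where $\mathcal R$ is a subquotient of $\cG_1^\vv/\cG_1$.

By Lemma \ref{lem:socle}(1) there are $A\subset T$ and $Z\subset X$ of codimension $\geq2$ such that on $(T\setminus A)\times(X\setminus Z)$ the sheaves $\cN$ and $\mathcal K$ are locally free and $\mathcal R$ has codimension $\geq3$. On this set
$$\mathcal Ext^1(\cG'/\cN,\cN)=\mathcal Ext^2(\mathcal R,\cN)=0.$$
So there $\cG'/\cN$ is locally a direct summand of $\cG'$. It is then reflexive, and $\mathcal R=0$ on this set.

Over $T\setminus A$, the image of $\cG'$ therefore contains $\cW\boxtimes F'$, where $F'=I_Z^mF$ and $m$ is large. The induced extension of $\cW\boxtimes F'$ by $\cN$ defines a section of
$$\bigoplus_j\mathcal Hom(\cW,\cW_j)\otimes\Ext^1(F',F_j)$$
on $T\setminus A$. It extends to $T$ by reflexivity, and it vanishes because $\cW$ is stable of slope $>a(\cG)$. So the extension splits locally on $T\setminus A$. A splitting extends to a map $\cW\boxtimes F\to\cG^\vv$ whose image is not contained in $\cN$. This contradicts the definition of $\cN$.
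\end{proof}

\begin{prop}\label{prop:filt}
There is a filtration $0=\cE_0\subset\dots\subset\cE_q=\cE$ by saturated subsheaves whose quotients $\cG_i$ satisfy $\cG_i^\vv=\cW_i\boxtimes F_i$, with $\cW_i$ stable of slope $a_i$, and $a_1\geq\dots\geq a_q$.
\end{prop}

\begin{proof}
Given $\cE_{i-1}$, put $\cG=\cE/\cE_{i-1}$. Choose a stable saturated subsheaf $\cW$, of slope $a_i=a(\cG)$, in one of the sheaves $\pi_*\mathcal Hom(F,\cG^\vv)$ above. Let $\cG_i=\cG\cap(\cW\boxtimes F)$, which is saturated in $\cG$ by Lemma \ref{lem:socle}(2). Lemma \ref{lem:max}, applied to $\cE_{i+1}/\cE_{i-1}$, shows that a weighted mean of $a_i$ and $a_{i+1}$ is at most $a(\cE_{i+1}/\cE_{i-1})\le a_i$. So $a_{i+1}\le a_i$.
\end{proof}

\subsection{Subsheaves of a constant family}

\begin{prop}\label{prop:quot}
Let $\cW$ be a stable sheaf of slope $a$ on $T$, let $F$ be a coherent sheaf on $X$, and let $\cG\subseteq\cW\boxtimes F$ have full rank. Then $\Phi_\cG\le aP_\cG$. If equality holds, there is $F'\subseteq F$ such that $\cG\subseteq\cW\boxtimes F'$, with quotient supported over a null set.
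\end{prop}

\begin{proof}
By Lemma \ref{lem:RR}(2) we may enlarge $\cG$ and suppose that the quotient has no $\mathcal O_T$-torsion. Let $T^0$ be a dense Zariski open set where $\cW$ is locally free and the quotient is flat. Replace $F$ by the sum of the images of the maps $G_t\to W_t\otimes F\to F$, for all $t\in T^0$ and all linear forms on $W_t$. We still have $\cG\subseteq\cW\boxtimes F$. Let $\cQ$ be the new quotient. It is enough to show that $\cQ\ne0$ implies $\Phi_\cQ>aP_\cQ$.

Let $e$ be the degree of $P_\cQ$. All components of the support of $\cQ$ dominate $T$, and the largest have codimension $n-e$. If one of the largest is not a product, the coefficient of $k^{e+1}$ in $\Phi_\cQ$ is positive by Lemma \ref{lem:RR}(1), and we are done. So let them be $T\times Z_1,\dots,T\times Z_s$, and put $Z=\bigcup Z_j$.

Take $m$ so large that $I_Z^m\cQ$ has codimension $>n-e$. Filter $F/I_Z^mF$ so that each quotient is either torsion-free on some $Z_j$ or has dimension $<e$. We take $F|_{Z_1}$ modulo torsion as the top quotient. This induces a filtration of $\cQ$, and we compute the coefficient of $k^e$ in $\Phi-aP$ for each of its quotients. No higher power of $k$ occurs.

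For a quotient of codimension $>n-e$, the coefficient is $\geq0$ by Lemma \ref{lem:RR}(1). Any other quotient $\cQ''$ is a quotient of $\cW\boxtimes F''$, with $F''$ torsion-free on some $Z_j$. By Lemma \ref{lem:RR}(3), its coefficient is a positive multiple of
$$\deg\cQ''_z-a\rk\cQ''_z,\qquad \cQ''_z=\cQ''|_{T\times\{z\}},$$
for general $z\in Z_j$. This is $\geq0$, because $\cQ_z''$ is a quotient of the semistable sheaf $\cW\otimes F''(z)$.

For the top quotient, $\cQ''_z$ has positive rank by Nakayama's lemma. Suppose that its coefficient is zero. Modulo sheaves with null support, $\cW$ is simple with scalar endomorphisms. So the kernel of $\cW\otimes F''(z)\to\cQ''_z$ is generically $\cW\otimes H$, for a proper subspace $H\subset F''(z)$. All the maps $G_t\to F$ used above then have image in $H$ at $z$. But their images generate $F$, a contradiction. Hence the coefficient of $k^e$ in $\Phi_\cQ-aP_\cQ$ is positive.
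\end{proof}

\subsection{The proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
Take the filtration of Proposition \ref{prop:filt}. We have $\deg\cE=\sum a_i\rk\cG_i$, and summation by parts gives
$$\deg(\cE)p-\Phi_\cE=\sum_{i=1}^q\big(a_iP_{\cG_i}-\Phi_{\cG_i}\big)+\sum_{i=1}^{q-1}(a_i-a_{i+1})\big(\rk(\cE_i)\,p-P_{\cE_i}\big).$$
The terms of the first sum are $\geq0$ by Proposition \ref{prop:quot}. Those of the second are $\geq0$ because the general $E_t$ is semistable. By \eqref{eq:neg}, all terms vanish.

Keep only the steps $\cE_i$ with $a_i>a_{i+1}$. Their general fibres have reduced polynomial $p$. So the general $E_t$ is S-equivalent to the sum of the fibres of the quotients of this coarser filtration. It suffices to show that each such quotient $\mathcal B$ has isomorphic general fibres.

By the equality case of Proposition \ref{prop:quot}, there is a null set $A$ such that, modulo sheaves supported over $A$, the sheaf $\mathcal B$ is an iterated extension of sheaves $\cW_i\boxtimes F_i'$. These $\cW_i$ are stable of one and the same slope. Enlarge $A$, keeping it null, so that they are locally free outside $A$, and so that any two which are isomorphic modulo sheaves with null support are isomorphic modulo sheaves supported on $A$.

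Work in the quotient of $\mathrm{Coh}(T)$ by the sheaves supported on $A$. There every morphism between two of the $\cW_i$ is zero or invertible. By induction on the length, their iterated extensions form a subcategory closed under kernels, cokernels and extensions. Its objects are locally free on $T\setminus A$.

For any coherent sheaf $G$ on $X$ we have
$$\mathcal Ext^j_\pi(G,\cW_i\boxtimes F'_i)=\cW_i\otimes\Ext^j(G,F_i').$$
By the long exact sequences, all the sheaves $\mathcal Ext^j_\pi(G,\mathcal B)$ belong to this subcategory. So they are locally free on $T\setminus A$, and therefore commute with base change there. Take $G=B_{t_0}$ with $t_0\notin A$. The identity of $G$ extends to a family of maps $G\to B_t$, and these are isomorphisms near $t_0$. As $T\setminus A$ is connected, the sheaves $B_t$ with $t\notin A$ are all isomorphic.

Thus $f$ is constant, which contradicts $f_*S\ne0$.
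\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y\subseteq M$ be compact and analytic. The vectors $(\langle S,\lambda_j\rangle)_j$, for $S\in\cH(Y)$ of mass one, form a compact convex subset of $\R^n$. By Theorem \ref{thm:pos} it does not contain $0$. So some linear form $(c_j)$ is positive on it. By Theorem \ref{thm:crit}, $\sum c_j\lambda_j$ is a K\"ahler class on $Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:base}]
We may suppose $T$ connected. The classifying map is finite, and its image is a compact analytic subset of $M$. A compact space which is finite over a K\"ahler space is K\"ahler \cite{Va2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
Let $E$ be semistable with $\ch(E)=r$, and let $G_i$ be its torsion-free Jordan--H\"older factors for slope-stability. For $n\geq2$, the Bogomolov inequality of \cite{BaS} and the Hodge index theorem give
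$$\ch_2(G_i)\,\omega^{n-2}\le\ch_2(G_i^\vv)\,\omega^{n-2}\le0,$$
with equality on the right only if $G_i^\vv$ is a unitary flat bundle. The left-hand sides add up to zero, so every $G_i^\vv$ is unitary flat. For $n=1$ this is the Narasimhan--Seshadri theorem. Comparing Hilbert polynomials gives $G_i=G_i^\vv$.

So every S-equivalence class contains a unitary flat bundle, whose monodromy is unique up to conjugation. The resulting bijection $\Hom(\pi_1(X),U(r))/U(r)\to M$ is continuous, by (T2) and Theorem \ref{thm:space}(1) applied to the family of flat bundles over $\Hom(\pi_1(X),GL_r(\C))$. Its source is compact, so it is a homeomorphism, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
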